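\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\bb}[1]{{\mathbb{#1}}}
\newcommand{\cl}[1]{{\mathcal{#1}}}
\newcommand{\fr}[1]{{\mathfrak{#1}}}
\newcommand{\M}{\mathbb M}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[The Akemann--Ostrand property]{Centralizers in irreducible lattices
and the Akemann--Ostrand property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
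\maketitle

\section{Introduction}

A countable group has the Akemann--Ostrand property if its left and right
regular representations are independent modulo compact operators. We study
this property for the discrete subgroups of
$PGL_2(k_1)\times PGL_2(k_2)$, where each $k_i$ is $\bb R$ or a field
$\bb Q_p$, and show that it depends only on centralizers. We begin with the
definitions and the main examples.

Let $\Gamma$ be a countable group and let $\Lambda=\Gamma\times\Gamma$ act on
$\Gamma$ by $(g,h)\gamma=g\gamma h^{-1}$. This gives a unitary representation
$\pi_0$ of $\Lambda$ on $\ell^2(\Gamma)$. A representation of $\Lambda$ is
{\em tempered} if it is weakly contained in the regular representation
$\lambda$. The group $\Gamma$ has the {\em Akemann--Ostrand property} (AO) if
$\pi_0$ becomes tempered in the Calkin algebra, that is, if
\[
\|\pi_0(a)\|_{\rm ess}\le\|\lambda(a)\|\,,\qquad a\in\bb C\Lambda\,.
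\]
The group von Neumann algebra $L(\Gamma)$ is {\em solid} if each of its
diffuse von Neumann subalgebras has an amenable relative commutant. The two
notions are linked by a theorem of Ozawa.

\begin{proposition}\label{ozawa} (\cite{oz})
If $\Gamma$ is exact and has (AO), then $L(\Gamma)$ is solid.
\end{proposition}

Countable linear groups are exact \cite{ghw}, and exactness passes to direct
products and subgroups. So all the groups below are exact.

A lattice in $PGL_2(k_1)\times PGL_2(k_2)$ is {\em irreducible} if both
projections are injective on it. Familiar examples are $PSL_2(\bb Z[1/p])$
and the Hilbert modular groups of real quadratic fields, such as
$PSL_2(\bb Z[\sqrt2])$. For distinct odd primes $p,l$ there are also the
lattices $\Gamma_{p,l}<PGL_2(\bb Q_p)\times PGL_2(\bb Q_l)$ built from integer
quaternions \cite{moz,rr}. The Cayley graph of $\Gamma_{p,l}$ is the product
of two trees, of degrees $p+1$ and $l+1$. These trees are the Cayley graphs of
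free subgroups $\Gamma_p$, $\Gamma_l$, with symmetric generating sets $S_p$,
$S_l$, and $S_pS_l=S_lS_p$.

\begin{example}\label{product}
Project $\Gamma_p$ to the first factor and $\Gamma_l$ to the second. The
direct product $\Gamma_p\times\Gamma_l$ is then a lattice in the same group as
$\Gamma_{p,l}$, with the same Cayley graph. Its von Neumann algebra is not
solid, because $L(\Gamma_p)$ commutes with $L(\Gamma_l)$. Hence it does not
have (AO).
\end{example}

Property (AO) is known for free groups \cite{ao}, for discrete subgroups of
rank one Lie groups \cite{sk}, and more generally for bi-exact groups. These
are the groups for which $\Lambda$ acts amenably on the Stone--\v Cech
boundary of $\Gamma$ \cite[Chapter 15]{bo}. Bi-exactness is a measure
equivalence invariant \cite{sa}, so none of the lattices above is bi-exact,
and the usual proof of (AO) is unavailable. Drimbe, Hoff and Ioana
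\cite{dhi} proved that the factors of irreducible lattices of this kind are
prime, which is weaker than solidity. R\u adulescu \cite{ra} studied a twisted
variant of (AO) for the partial action of $PGL_2(\bb Z[1/p])$ on
$PSL_2(\bb Z)$. Bassi and R\u adulescu \cite{br} obtained a mixing property
weaker than (AO) for $SL_3(\bb Z)$, and named $SL_2(\bb Z[1/p])$ as a further
case to be studied. We know of no earlier proof of (AO) for a lattice of
higher rank.

Our main result, Theorem~\ref{main}, is that for a discrete subgroup $\Gamma$
of $PGL_2(k_1)\times PGL_2(k_2)$ the following are equivalent: every infinite
subgroup has an amenable centralizer; $\Gamma$ has (AO); $L(\Gamma)$ is solid.
In particular {\em every irreducible lattice has (AO) and a solid von Neumann
algebra}. It follows that neither property is invariant under measure
equivalence or quasi-isometry.

The starting point is the idea behind the commutative transitivity of
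$\Gamma_{p,l}$ in the work of Rattaggi and Robertson \cite{rr}, following
\cite{moz}: what commutes with a quaternion is determined by the direction of
its pure part. We use such directions to obtain amenability at infinity. A
measure on the boundary of $\Gamma$ induces a measure $\nu$ on one of the
factors. At an atom $z$ of $\nu$, the direction of $z^{-1}\gamma$ gives an
equivariant map to the measures on the projective line. If $\nu$ has no atoms
and its dimension is less than $3$, we construct such a map from the small
scale structure of $\nu$. In the remaining case $\nu$ is close enough to Haar
measure for temperedness to follow by counting.

\section{Axes and boundary maps}

In this section and the next, $k$ is $\bb R$ or $\bb Q_p$, $G=PGL_2(k)$,
$\bb P^1=\bb P^1(k)$, and $\fr g$ is the space of $2\times 2$ matrices of trace
zero. For $x\in G-\{1\}$, let $\tau(x)\in\bb P(\fr g)$ be the line spanned by
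$x-\frac12\tr x$. This is the matrix form of the map $\tau$ of
\cite[Section 2]{rr}. Clearly $\tau(hxh^{-1})=\Ad(h)\tau(x)$.

\begin{lemma}\label{axis}
(a) The centralizer of any $x\in G-\{1\}$ is virtually abelian.

(b) There is a $G$-equivariant Borel map
$\alpha:\bb P(\fr g)\to\Prob(\bb P^1)$.
\end{lemma}

\begin{proof}
(a) An element of the centralizer conjugates a matrix representing $x$ to
$\pm$ itself. Those giving the sign $+$ come from the commutative algebra
$k[x]$.

(b) Let $0\ne w\in\fr g$. If $w$ has eigenlines over $k$, let $\alpha(kw)$ be
the uniform measure on these one or two points. Otherwise
$k[w]^\times/k^\times$ is a compact group acting simply transitively on
$\bb P^1$, and we let $\alpha(kw)$ be its invariant probability measure.
\end{proof}

Let $\Lambda$ be any countable group with a homomorphism
$s\mapsto(g_s,h_s)$ to $G\times G$. It acts on $G$ by $sy=g_syh_s^{-1}$.

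\begin{definition}
Let $X$ be a $\Lambda$-space. A {\bf right boundary map} on $X$ is a Borel map
$\theta:X\to\Prob(\bb P^1)$ such that $\theta(sx)=h_s\theta(x)$. A {\bf left
boundary map} is defined with $g_s$ in place of $h_s$. A unitary
representation $\pi$ of $\Lambda$ {\bf lives over} $X$ if it is equipped with
a projection valued measure $P$ on $X$ such that $\pi(s)P(E)\pi(s)^*=P(sE)$.
\end{definition}

The following lemma is a standard use of amenability.

\begin{lemma}\label{amen}
Suppose that $\pi$ lives over $X$, and that $X$ has left and right boundary
maps. Then $\pi$ is weakly contained in $\pi\otimes L^2(G\times G)$, where
$\Lambda$ acts on $L^2(G\times G)$ by left translation.
\end{lemma}

\begin{proof}
Since $\bb P^1$ is the quotient of $G$ by a solvable group, the action on it
is amenable \cite[Section 2]{ad}. That is, there are continuous maps $f_n$
from $\bb P^1$ to the probability densities on $G$ such that
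$\sup_\xi\|hf_n(\xi)-f_n(h\xi)\|_1\to0$ for each $h\in G$. Integrate $f_n$
against the two boundary maps, multiply, and take the square root. This gives
unit vectors $\zeta_n(x)\in L^2(G\times G)$ with
$\sup_x\|s\zeta_n(x)-\zeta_n(sx)\|_2\to0$ for each $s$. If $(e_i)$ is an
orthonormal basis of $L^2(G\times G)$, then the isometries
\[
v\mapsto\sum_i\Big(\int\langle\zeta_n(x),e_i\rangle\,dP(x)\Big)v\otimes e_i
\]
asymptotically intertwine the two representations.
\end{proof}

We also need a volume estimate. Let $m$ be a Haar measure on $G$, and write
$\|g\|$ for the operator norm of $\Ad g$.

\begin{lemma}\label{volume}
If $C\subset G$ is compact, then as $R\to\infty$
\[
\int_{\|g\|\le R}\int_G m(C\cap gCh^{-1})^2\,dh\,dg=O(\log R)\,.
\]
\end{lemma}

\begin{proof}
By Fubini's theorem, $\int_Gm(C\cap gCh^{-1})\,dh=m(C)^2$. Let
$D\supset CC^{-1}$ be a compact set, invariant under conjugation by the
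standard maximal compact subgroup. If $y,y'\in C\cap gCh^{-1}$ then
$y'y^{-1}\in D\cap gDg^{-1}$. Therefore
$m(C\cap gCh^{-1})\le m(D\cap gDg^{-1})$.

To bound this we may assume that $g=\diag(c,1)$ with $|c|\ge1$, so that
$\|g\|$ is comparable to $|c|$. A matrix of norm $1$ representing an element of
$D\cap gDg^{-1}$ has lower left entry $O(|c|^{-1})$. Hence
$m(D\cap gDg^{-1})=O(\|g\|^{-1})$. The result follows, since
$m\{g:\|g\|\le R\}=O(R)$.
\end{proof}

\section{Quasi-invariant measures and their dimension}

Let $\nu$ be a non-atomic, $\Lambda$-quasi-invariant probability measure on
$G$. We discard invariant null sets without comment. Choose a plane of measure
zero in $\bb P(M_2(k))\supset G$, and identify its complement with $W=k^3$.
Each $s\in\Lambda$ is analytic near almost every $y$, with derivative
$T=D_ys\in GL(W)$. Left translation by $y$ gives a linear isomorphism
$\iota_y:\fr g\to W$, and
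\begin{equation}\label{iota}
T\iota_y=\iota_{sy}\Ad(h_s)\,.
\end{equation}

\begin{notation}
Put $\varpi=q=p$ if $k=\bb Q_p$, and $\varpi=\frac12$, $q=2$ if $k=\bb R$.
Logarithms are to base $q$. A {\bf body} is a compact open subgroup of $W$ in
the first case, and a compact symmetric convex neighbourhood of $0$ in the
second. Thus $B+B\subset\varpi^{-1}B$ for every body $B$. Let $B_0$ be the
unit ball, and put
\[
\nu_j(y,B)=\nu(y+\varpi^jB)\,,\qquad \nu_j(y)=\nu_j(y,B_0)\,.
\]
Two bodies are {\bf comparable} if each lies in a bounded multiple of the
other. In this section, implied constants depend only on $k$ unless we say
otherwise.
\end{notation}

We say that $\nu$ has {\em full dimension} on $Y\subset G$ if
$-\frac1N\log\nu_N(y)\to3$ in measure on $Y$, along some sequence of integers
$N\to\infty$.

\begin{proposition}\label{dich}
There is an invariant Borel set $Y\subset G$ such that $\nu$ has full
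dimension on $Y$, and $G-Y$ has a right boundary map.
\end{proposition}

The proof occupies the rest of the section. The statement is in the spirit of
the rigidity of stationary measures \cite{bq}, although $\nu$ is only assumed
to be quasi-invariant. Averaging over scales, and the semicontinuity in
Lemma~\ref{delta}, are modelled on the work of Hochman and Shmerkin \cite{hs}.
The use of extremal subspaces is familiar from Brascamp--Lieb inequalities
\cite{bcct}; compare also the subcritical projection estimates of \cite{bh}.

\begin{lemma}\label{ineq}
Let $\mu$ be a finite measure on $W$ and let $B,B'$ be bodies.

(a) If $B$ is covered by $n$ translates of $\varpi B'$, then
\[
\int\frac{\mu(y+B)}{\mu(y+B')}\,d\mu(y)\le n\mu(W)\,.
\]

(b) With $B_-=\varpi^{-1}(B\cap B')$ and $B_+=\varpi^{-1}(B+B')$,
\[
\int\frac{\mu(y+B)\,\mu(y+B')}{\mu(y+B_-)\,\mu(y+B_+)}\,d\mu(y)\le\mu(W)\,.
\]
\end{lemma}

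\begin{proof}
Note that $\int_E\mu(y+B')^{-1}d\mu(y)\le1$ whenever $E-E\subset B'$. Part (a)
follows by Fubini's theorem. The integral in (b) equals
\[
\iint\bigg(\int_E\frac{d\mu(y)}{\mu(y+B_-)\,\mu(y+B_+)}\bigg)
d\mu(y_1)\,d\mu(y_2)\,,
\]
where $E=(y_1+B)\cap(y_2+B')$. Here $E-E\subset B_-$, and
$y_1+B+B'\subset y+B_+$ for $y\in E$. So the inner integral is at most
$\mu(y_1+B+B')^{-1}$. It vanishes unless $y_2\in y_1+B+B'$. Now integrate over
$y_2$ and then over $y_1$.
\end{proof}

Fix a free ultrafilter on $\bb N$. If $(u_j)$ is a bounded sequence in
$L^2(\nu)$, let $\M u_j\in L^2(\nu)$ be the weak limit of
$\frac1N\sum_{j=0}^{N-1}u_j$ along this ultrafilter. The mean $\M$ is linear
and shift invariant, and it commutes with restriction to Borel sets. If
$\liminf u_j\ge0$ almost everywhere then $\M u_j\ge0$. Also $\M$ commutes with
composition by $s\in\Lambda$, on sets where the Radon--Nikodym derivative of
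$s$ is bounded above and below.

Choose a countable family $\cl F$ of bodies which contains $B_0$, is closed
under sums, intersections and multiplication by $\varpi^{\pm1}$, and has a
member between $B$ and $\varpi^{-1}B$ for every body $B$. For $B\in\cl F$ put
\[
\ell_j(y,B)=\log\frac{\nu_j(y)}{\nu_j(y,B)}\,,\qquad F_y(B)=\M\ell_j(y,B)\,.
\]
The sequence $\ell_j$ is bounded in $L^2(\nu)$, by Lemma~\ref{ineq}(a). For an
arbitrary body $B$, let $F_y(B)$ be the supremum of $F_y(B')$ over
$B\subset B'\in\cl F$. Finally, put $t=t(y)=F_y(\varpi B_0)$. This is the weak
limit of
\[
t_N=\frac1N\log\frac{\nu_0(y)}{\nu_N(y)}\,.
\]
Lemma~\ref{ineq}(a) gives $\int q^{Nt_N}d\nu=O(q^{3N})$, and hence
\begin{equation}\label{three}
\int(t_N-3)_+\,d\nu\to0\,.
\end{equation}
In particular $0\le t\le3$.

\begin{lemma}\label{F}
For almost every $y$, the following hold for all bodies $B,B'$ and all
$s\in\Lambda$.
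\begin{itemize}
\item[(a)] $F_y(\varpi B)=F_y(B)+t$, and $F_y(B)\ge F_y(B')$ if $B\subset B'$;
\item[(b)] $F_y(B\cap B')+F_y(B+B')\le F_y(B)+F_y(B')+O(1)$;
\item[(c)] $F_{sy}(TB)-F_{sy}(TB')=F_y(B)-F_y(B')+O(1)$, where $T=D_ys$.
\end{itemize}
In particular $t(sy)=t(y)$.
\end{lemma}

\begin{proof}
(a) Use $\ell_j(y,\varpi B)=\ell_j(y,\varpi B_0)+\ell_{j+1}(y,B)$ and the
positivity of $\M$. Note the consequence that $F_y$ changes by $O(1)$ when a
body is replaced by a comparable one.

(b) We may assume that $B,B'\in\cl F$. Let $E$ have positive measure. Apply
Lemma~\ref{ineq}(b) to $\nu|_E$, $\varpi^jB$ and $\varpi^jB'$. By Jensen's
inequality, the logarithm of the integrand has nonpositive integral over $E$.
By the Lebesgue--Besicovitch density theorem, this logarithm differs from
\[
\ell_j(y,B_-)+\ell_j(y,B_+)-\ell_j(y,B)-\ell_j(y,B')
\]
by a term which tends to $0$ almost everywhere on $E$. That term is bounded in
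$L^2(\nu|_E)$, by Lemma~\ref{ineq}(a). Since $E$ is arbitrary,
$F_y(B_-)+F_y(B_+)\le F_y(B)+F_y(B')$ almost everywhere.

(c) Let $B_1,B_2,B_1',B_2'\in\cl F$, and consider the set of $y$ for which
$TB_1\subset\varpi B_1'$ and $B_2'\subset\varpi TB_2$. For such $y$ and large
$j$,
\[
s(y+\varpi^jB_1)\subset sy+\varpi^jB_1'\,,\qquad
sy+\varpi^jB_2'\subset s(y+\varpi^jB_2)\,.
\]
For $i=1,2$, the ratios $\nu(s(y+\varpi^jB_i))/\nu_j(y,B_i)$ converge almost
everywhere to the same positive Radon--Nikodym derivative. Therefore
\[
\ell_j(sy,B_2')-\ell_j(sy,B_1')\ge\ell_j(y,B_2)-\ell_j(y,B_1)-o(1)\,.
\]
Applying $\M$ gives $F_{sy}(B_2')-F_{sy}(B_1')\ge F_y(B_2)-F_y(B_1)$ almost
everywhere on this set. Given $y$, the bodies $B_2,B_1,B_2',B_1'$ can be
chosen comparable to $B,B',TB,TB'$ respectively. This proves one inequality,
and the other follows on exchanging $B$ and $B'$. For the last assertion take
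$B=\varpi^nB'$ and let $n\to\infty$.
\end{proof}

For a subspace $U$ of $W$ and $n\ge0$, put
\[
B(U,n)=B_0\cap(U+\varpi^nB_0)\,,\qquad a_n(U)=F_y(B(U,n))\,.
\]

\begin{lemma}\label{delta}
For almost every $y$ and all $U$, the limit
\[
\delta_y(U)=\lim_{n\to\infty}\frac{a_n(U)}{n}-\frac t3\codim U
\]
exists, and $a_n(U)\le n\big(\delta_y(U)+\frac t3\codim U\big)+O(1)$. The
function $\delta_y$ is lower semicontinuous and vanishes at $0$ and $W$.
Moreover $\delta_{sy}(TU)=\delta_y(U)$, and
\begin{equation}\label{submod}
\delta_y(U\cap U')+\delta_y(U+U')\le\delta_y(U)+\delta_y(U')\,.
\end{equation}
\end{lemma}

\begin{proof}
The intersection and the sum of $B(U,n+n')$ and $\varpi^nB_0$ are comparable
to $\varpi^nB(U,n')$ and $B(U,n)$ respectively. So Lemma~\ref{F} gives
\begin{equation}\label{super}
a_{n+n'}(U)\ge a_n(U)+a_{n'}(U)-c\,,
\end{equation}
where $c$ depends only on $k$. Hence $a_n(U)/n$ converges to
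$\sup_n(a_n(U)-c)/n$. For fixed $n$, the bodies $B(U,n)$ and $B(U',n)$ are
comparable as soon as $U'$ is within $q^{-n}$ of $U$, and so
\begin{equation}\label{near}
a_n(U')=a_n(U)+O(1)\,.
\end{equation}
Lower semicontinuity follows from these two facts. Also $a_n(W)=0$ and
$a_n(0)=nt$.

Now allow the constants to depend on $U,U',T$, but not on $n$. In a basis
adapted to both $U$ and $U'$, one sees that the intersection and the sum of
$B(U,n)$ and $B(U',n)$ are comparable to $B(U\cap U',n)$ and $B(U+U',n)$.
Also $TB(U,n)$ is comparable to $B(TU,n)$. The remaining assertions follow
from Lemma~\ref{F}(b),(c).
\end{proof}

The function $(y,U)\mapsto\delta_y(U)$ is Borel. The sets and maps derived
from it below are therefore measurable, by the measurable projection theorem.
Let $A$ be the invariant set of those $y$ for which $\delta_y$ vanishes
identically.

\begin{lemma}\label{offA}
There is a right boundary map on $G-A$.
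\end{lemma}

\begin{proof}
Identify $W$ with $\fr g$ by $\iota_y$. By (\ref{iota}), $T$ becomes
$\Ad(h_s)$. For $\xi\in\bb P^1$, let $\fr b_\xi$ be the plane of elements of
$\fr g$ preserving $\xi$, and let $\fr n_\xi\subset\fr b_\xi$ be the line of
nilpotent ones. Put
\[
Z_y=\{\xi\in\bb P^1:\delta_y(\fr n_\xi)=\delta_y(\fr b_\xi)=0\}\,.
\]
The function $\delta_y$ attains its minimum. By (\ref{submod}), the minimizing
subspaces are closed under sums and intersections. There are four cases, each
defining an invariant set of points $y$.

{\em The minimum is negative.} The smallest minimizer is then a line or a
plane. If it is a plane, replace it by its orthogonal line for the Killing
form. Now apply the map $\alpha$ of Lemma~\ref{axis}.

{\em The minimum is $0$, and $Z_y$ is finite and nonempty.} Take the uniform
measure on $Z_y$.

{\em The minimum is $0$, and $Z_y$ is empty.} Fix a body $B\subset\fr g$, and
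put $f_y(h)=F_y(\Ad(h)B)$ for $h\in G$. We claim that $f_y(h)\to\infty$ as
$h\to\infty$. By the Cartan decomposition, $\Ad(h)B$ is comparable to a box
with sides $q^n,1,q^{-n}$, in a bounded basis adapted to some flag
$\fr n_\xi\subset\fr b_\xi$. Here $n\to\infty$ as $h\to\infty$, and the
constants may depend on $y$. The sum and the intersection of this box with
$B_0$ are comparable to $\varpi^{-n}B(\fr n_\xi,n)$ and $B(\fr b_\xi,n)$. By
Lemma~\ref{F},
\[
f_y(h)\ge a_n(\fr n_\xi)+a_n(\fr b_\xi)-nt-O_y(1)\,.
\]
For each $\xi$, the right side grows at the rate
$\delta_y(\fr n_\xi)+\delta_y(\fr b_\xi)>0$. By (\ref{super}) and
(\ref{near}), it tends to infinity uniformly on a neighbourhood of $\xi$. The
claim follows, as $\bb P^1$ is compact.

Let $\Omega_y=\{h:f_y(h)\le\inf f_y+4\}$. This set has nonempty interior, by
Lemma~\ref{F}(a). By Lemma~\ref{F}(c), the union
$\Omega'_y=\bigcup_sh_s^{-1}\Omega_{sy}$ lies in a sublevel set of $f_y$, so
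it is relatively compact. It satisfies $\Omega'_{sy}=h_s\Omega'_y$. Take the
image of the normalized Haar measure on $\Omega'_y$ under $h\mapsto h\xi_0$,
for a fixed $\xi_0\in\bb P^1$.

{\em The minimum is $0$, and $Z_y$ is infinite.} The lines $\fr n_\xi$ form a
nonsingular conic in $\bb P(\fr g)$. So the zero set of $\delta_y$ contains
four points of this projective plane, no three of which are collinear. By von
Staudt's construction, joins and intersections generate from them every point
and line which is rational in the frame they define. These are dense, because
$\bb Q$ is dense in $k$. The zero set is closed, by lower semicontinuity.
Hence $y\in A$.
\end{proof}

On $A$, we show that a deficit in dimension is due to long ranges of scales in
which the measure of a ball hardly changes. For an integer $r\ge1$, let
$\chi_{r,j}$ be the characteristic function of the set where
$\log(\nu_{j-r}(y)/\nu_{j+r}(y))\le1/r$. It decreases with $r$. The next proof
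starts with the averaging used by Kaufman \cite{ka} for Marstrand's projection
theorem.

\begin{lemma}\label{gaps}
For every $r$, we have $\M\chi_{r,j}\ge1-t/3$ almost everywhere on $A$.
\end{lemma}

\begin{proof}
Fix $n\ge2$, and let $dU$ be the probability measure on the planes in $W$
which is invariant under the linear isometries. By choosing one body for each
part of a fine finite partition, we obtain bodies $B_U\in\cl F$, contained in
and comparable to $B(U,n)$, of which only finitely many are distinct. On $A$
we have $F_y(B_U)\le nt/3+O(1)$, by Lemma~\ref{delta}.

If $0\le i<n$, a vector of $\varpi^iB_0-\varpi^{i+1}B_0$ (set difference) lies
in $B(U,n)$ with probability $O(q^{i-n})$. Therefore
\[
\int\nu_j(y,B_U)\,dU=O\Big(\sum_{i=0}^nq^{i-n}\nu_{j+i}(y)\Big)\,.
\]
Put $d_{j,i}=\log(\nu_j(y)/\nu_{j+i}(y))\ge0$, and let $I=I_j(y)$ be the least
$i\in[0,n]$ which minimizes $d_{j,i}+n-i$. Jensen's inequality gives
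\[
\int\ell_j(y,B_U)\,dU\ge d_{j,I}+n-I-O(\log n)\,.
\]
Hence
\begin{equation}\label{marstrand}
\M(d_{j,I}+n-I)\le nt/3+O(\log n)\quad\text{on }A\,.
\end{equation}
In particular $\M I\ge n(1-t/3)-O(\log n)$ on $A$.

Let $e_j=\max_{0\le i\le n}\big(d_{j,n}-d_{j,i}-3(n-i)\big)\ge0$. By
Lemma~\ref{ineq}(a), $\int q^{e_j}d\nu=O(n)$, and so
$\int e_j\,d\nu=O(\log n)$. Now
\[
3(d_{j,I}+n-I)\ge2d_{j,I}+d_{j,n}-e_j\,,
\]
and $\M d_{j,n}=nt$. Comparison with (\ref{marstrand}) shows that
\[
\int_A\M d_{j,I}\,d\nu=O(\log n)\,.
\]
Finally, the sum of $\log(\nu_{j+i-r}/\nu_{j+i+r})$ over $r\le i\le I-r$ is at
most $2rd_{j,I}$. At most $2r^2d_{j,I}$ of its terms can exceed $1/r$. Thus
\[
\sum_{i=1}^n\chi_{r,j+i}\ge I-2r-2r^2d_{j,I}\,.
\]
Apply $\M$, divide by $n$, and let $n\to\infty$.
\end{proof}

\begin{lemma}\label{onA}
There is a right boundary map on $\{y\in A:t(y)<3\}$.
\end{lemma}

\begin{proof}
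Let $\mu_{y,j}$ be the normalized restriction of $\nu$ to $y+\varpi^jB_0$. Two
independent points $y',y''$ with this law are almost surely distinct, since
$\nu$ has no atoms. Let $\omega_{y,j}\in\Prob(\bb P(W))$ be the law of the
line spanned by $y''-y'$. Define measures $\theta_y^r$ on $\bb P(W)$ by
\[
\theta_y^r(\phi)=\M\big(\chi_{r,j}(y)\,\omega_{y,j}(\phi)\big)\,,
\]
for $\phi$ in a countable dense subset of $C(\bb P(W))$. They decrease with
$r$. By Lemma~\ref{gaps}, their limit $\theta_y$ has mass at least $1-t/3>0$.

Fix $s\in\Lambda$, and let $y$ be a Lebesgue point of its Radon--Nikodym
derivative. If $r$ is large in terms of $T=D_ys$, then for all large $j$
\[
s(y+\varpi^{j+2r}B_0)\subset sy+\varpi^{j+r}B_0\subset
sy+\varpi^{j-r}B_0\subset s(y+\varpi^{j-2r}B_0)\,.
\]
Suppose that $\chi_{2r,j}(y)=1$. The measures of the largest and smallest of
these sets are then in ratio at most $q^{1/(2r)}+o(1)$, as $j\to\infty$. It
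follows that $\chi_{r,j}(sy)=1$ if $j$ is large, and that $\mu_{sy,j}$ is
within $O(1/r)+o(1)$ of $s_*\mu_{y,j}$ in total variation. Moreover, the
distance between the lines spanned by $sy''-sy'$ and by $T(y''-y')$ tends to
$0$ as $y',y''\to y$. So, for $\phi\ge0$,
\[
\theta^r_{sy}(\phi)\ge\theta_y^{2r}(\phi\circ T)-O(\|\phi\|_\infty/r)\,.
\]
Letting $r\to\infty$ gives $\theta_{sy}\ge T_*\theta_y$. The same argument for
$s^{-1}$ gives equality. Normalize $\theta_y$, transfer it to $\bb P(\fr g)$
by $\iota_y^{-1}$, and integrate $\alpha$ against it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{dich}]
Let $Y=\{y\in A:t(y)=3\}$. Lemmas~\ref{offA} and~\ref{onA} provide a right
boundary map on $G-Y$. Along the ultrafilter,
$\int_Y(t_N-3)\,d\nu\to0$. By (\ref{three}), a subsequence of $t_N$ therefore
converges to $3$ in $L^1(\nu|_Y)$. Since $\frac1N\log\nu_0(y)\to0$ almost
everywhere, $\nu$ has full dimension on $Y$.
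\end{proof}

\section{The Akemann--Ostrand property and solidity}

Let $G_i=PGL_2(k_i)$, where each $k_i$ is $\bb R$ or a field $\bb Q_p$, and
let $\Gamma$ be a discrete subgroup of $G_1\times G_2$. The image of
$s\in\Lambda=\Gamma\times\Gamma$ in $G_i\times G_i$ is written $(g_i,h_i)$.
Let $\sigma_i$ be the representation of $\Lambda$ on $L^2(G_i\times G_i)$ by
left translation. Since $\Gamma$ is discrete, $\sigma_1\otimes\sigma_2$ is a
multiple of $\lambda$. By Fell's absorption principle,
$\pi\otimes\sigma_1\otimes\sigma_2$ is tempered for every representation $\pi$.

In the following lemma we use the notation of Section~3 with $G=G_1$. The last
step of the proof is the argument of Cowling, Haagerup and Howe \cite{chh}.

\begin{lemma}\label{full}
Suppose that $\pi$ lives over $G_1$, and that its projection valued measure
$P$ is absolutely continuous with respect to $\nu|_Y$, where $\nu$ has full
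dimension on $Y$. Then $\pi'=\pi\otimes\sigma_2$ is tempered.
\end{lemma}

\begin{proof}
Let $b=a^*a$ with $a\in\bb C\Lambda$, and suppose that
$\|\pi'(b)\|>r>\|\lambda(b)\|$. The spectral projection $Q$ of $\pi'(b)$ for
$[r,\infty)$ is nonzero. By density, $Q(v\otimes u)\ne0$ for some
$u\in C_c(G_2\times G_2)$ and some vector $v$ such that the measure
$\|P(\cdot)v\|^2$ is bounded by a multiple of $\nu|_{Y\cap C}$, where
$C\subset G_1\cap W$ is compact. Let $C'$ be a compact neighbourhood of $C$.
Choose $L\ge1$ so that $\|g_1\|,\|h_1\|\le q^L$ on the support of $b$, and fix
$\varepsilon>0$. Implied constants may depend on all these choices.

Let $N$ run through the sequence in the definition of full dimension, and put
\[
C_N=\{y\in C:\nu_N(y)\le q^{-(3-\varepsilon)N}\}\,,\quad v_N=P(C_N)v\,,\quad
n=\lfloor N/2L\rfloor\,.
\]
Then $v_N\to v$. Let $s$ lie in the support of $b^n$, so that
$\|g_1\|,\|h_1\|\le q^{N/2}$. If $N$ is large and $y\in C\cap sC$, then the
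ball $y+\varpi^NB_0$ lies in $C'\cap sC'$. Indeed, a point of this ball has the
form $yx$, with $x$ within $O(q^{-N})$ of $1$. We have
$s^{-1}(yx)=(s^{-1}y)h_1^{-1}xh_1$, and $h_1^{-1}xh_1$ is within $O(q^{-N/2})$
of $1$.

Take a maximal subset of $C_N\cap sC_N$ whose points are more than $q^{-N}$
apart. The balls of radius $q^{-N}$ about these points cover $C_N\cap sC_N$,
and those of radius $q^{-N-1}$ are disjoint. So there are
$O(q^{3N}m(C'\cap sC'))$ such points, and
\[
\nu(C_N\cap sC_N)=O\big(q^{\varepsilon N}m(C'\cap sC')\big)\,.
\]
The same bound holds for $\nu(C_N\cap s^{-1}C_N)$, since the support of $b^n$
is symmetric and $m$ is invariant. Therefore
\begin{align*}
|\langle\pi(s)v_N,v_N\rangle|
&\le\|P(C_N\cap s^{-1}C_N)v\|\,\|P(C_N\cap sC_N)v\|\\
&=O\big(q^{\varepsilon N}m(C'\cap sC')\big)\,.
\end{align*}

The coefficient $\langle\sigma_2(s)u,u\rangle$ is bounded, and vanishes unless
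$(g_2,h_2)$ lies in a fixed compact set. By discreteness, the points
$(g_1,h_1)$ of such elements $s$ have neighbourhoods $g_1V\times h_1V$ of
bounded overlap, where $V$ is a fixed compact symmetric neighbourhood of $1$.
For $(g,h)$ in such a neighbourhood, $C'\cap sC'\subset C''\cap gC''h^{-1}$,
with $C''=VC'V$. It follows from Lemma~\ref{volume} that
\[
\sum_{s\in\operatorname{supp}b^n}
|\langle\pi'(s)(v_N\otimes u),v_N\otimes u\rangle|^2=O(q^{2\varepsilon N}N)\,.
\]
Since $\|b^n\|_2\le\|\lambda(b)\|^n$, the Cauchy--Schwarz inequality gives
\begin{align*}
r^n\|Q(v_N\otimes u)\|^2
&\le\langle\pi'(b^n)(v_N\otimes u),v_N\otimes u\rangle\\
&=O\big(\|\lambda(b)\|^nq^{\varepsilon N}N^{1/2}\big)\,.
\end{align*}
Taking $n$-th roots, we obtain $r\le\|\lambda(b)\|q^{2L\varepsilon}$. This is
false for small $\varepsilon$.
\end{proof}

We are now ready for the main result.

\begin{theorem}\label{main}
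Let $\Gamma$ be a discrete subgroup of $PGL_2(k_1)\times PGL_2(k_2)$, where
each $k_i$ is $\bb R$ or a field $\bb Q_p$. Then the following are equivalent.
\begin{itemize}
\item[(a)] Every infinite subgroup of $\Gamma$ has an amenable centralizer;
\item[(b)] $\Gamma$ has the Akemann--Ostrand property;
\item[(c)] $L(\Gamma)$ is solid.
\end{itemize}
\end{theorem}

We first recall a construction which goes back to Furstenberg; see \cite{br}.
Let $X=\beta\Gamma-\Gamma$ be the Stone--\v Cech boundary. The projection
$\gamma\mapsto\gamma_i$ from $\Gamma$ to $G_i$ extends to a continuous
$\Lambda$-equivariant map
\[
y_i:\beta\Gamma\to\bb P(M_2(k_i))\,.
\]
Since $\Gamma$ is discrete, at least one of $y_1(x),y_2(x)$ is singular for
each $x\in X$. On the set where $y_i(x)$ is singular, its image and its kernel
define left and right boundary maps for $G_i$.

\begin{proof}[Proof of Theorem~\ref{main}]
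$(b)\Rightarrow(c)$ is Proposition~\ref{ozawa}.

$(c)\Rightarrow(a)$. If $H<\Gamma$ is infinite then $L(H)$ is diffuse, and its
relative commutant contains the von Neumann algebra of the centralizer of $H$.

$(a)\Rightarrow(b)$. The Calkin algebra contains
$C(X)=\ell^\infty(\Gamma)/c_0(\Gamma)$, on which $\pi_0$ implements the action
of $\Lambda$. So it is enough to show that $\pi$ is tempered whenever it is
the unitary part of a covariant representation of $(C(X),\Lambda)$. Such a
$\pi$ lives over $X$. We may assume that the covariant representation has a
cyclic vector $v$. Then $P$ has the same null sets as the quasi-invariant
measure $\mu=\sum_sc_s\|P(\cdot)\pi(s)v\|^2$, where the $c_s$ are positive and
summable.

Suppose first that both projections of $\Gamma$ have finite kernel. We split
$X$ into finitely many invariant Borel sets, and consider the corresponding
summands of $\pi$ one at a time. If a set has left and right boundary maps for
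both $G_1$ and $G_2$, then Lemma~\ref{amen}, used twice, shows that its
summand $\pi_1$ is weakly contained in $\pi_1\otimes\sigma_1\otimes\sigma_2$,
and so is tempered. This applies to the set where $y_1$ and $y_2$ are both
singular.

By symmetry, it remains to consider the set $X_1$ where $y_1$ is invertible.
Here $y_2$ is singular, so there are boundary maps for $G_2$. Also, if
$\theta$ is a right boundary map for $G_1$ on an invariant subset of $X_1$,
then $x\mapsto y_1(x)\theta(x)$ is a left one. The image of $\mu|_{X_1}$ under
$y_1$ is a quasi-invariant measure on $G_1$. Let $Z$ be its countable,
invariant set of atoms.

For $z\in Z$, the axis $\tau(z^{-1}\gamma_1)$ is defined for all but finitely
many $\gamma\in\Gamma$. By continuous extension it defines a map
$\tau_z:X\to\bb P(\fr g)$. Now
\[
(sz)^{-1}(s\gamma)_1=h_1(z^{-1}\gamma_1)h_1^{-1}\,,
\]
and so $\tau_{sz}(sx)=\Ad(h_1)\tau_z(x)$ for all $x\in X$. Therefore
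$x\mapsto\alpha(\tau_{y_1(x)}(x))$ is a right boundary map on
$X_1\cap y_1^{-1}(Z)$, and the summand over this set is tempered.

If the image measure has a non-atomic part, normalize it, call it $\nu$, and
let $Y\subset G_1-Z$ be given by Proposition~\ref{dich}. Over the complement
of $Y\cup Z$ there is again a right boundary map. The summand $\pi_1$ over $Y$
is weakly contained in $\pi_1\otimes\sigma_2$ by Lemma~\ref{amen}, and
$\pi_1\otimes\sigma_2$ is tempered by Lemma~\ref{full}. Hence $\pi$ is
tempered.

Finally, suppose that the kernel $H$ of the projection to $G_1$, say, is
infinite. It is a discrete subgroup of $G_2$. If $H$ is amenable then it is
virtually cyclic, as is every amenable discrete subgroup of $G_2$. So $\Gamma$
has a normal infinite cyclic subgroup, whose centralizer has index at most
$2$. By (a), $\Gamma$ is amenable, and every representation of $\Lambda$ is
tempered.

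If $H$ is not amenable, then (a) shows that the projection to $G_2$ has finite
kernel, because this kernel commutes with $H$. The image in $G_2$ is discrete.
Indeed, an element close to $1$ which normalizes $H$ must centralize a given
finitely generated non-amenable subgroup of $H$, and so is trivial by
Lemma~\ref{axis}(a). Thus $y_2$ is singular on all of $X$, and $\sigma_2$ is
tempered. By Lemma~\ref{amen}, so is $\pi$.
\end{proof}

Lemma~\ref{axis}(a) shows that condition (a) holds as soon as $\Gamma$ embeds
in one of the factors.

\begin{corollary}\label{lattices}
Every irreducible lattice in $PGL_2(k_1)\times PGL_2(k_2)$ has the
Akemann--Ostrand property, and its von Neumann algebra is solid. This applies
to $PSL_2(\bb Z[1/p])$, to the Hilbert modular groups of real quadratic
fields, and to the groups $\Gamma_{p,l}$.
\end{corollary}

Peterson's survey \cite[Section 4.1]{pe} asks whether a group which is not
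bi-exact can have a solid von Neumann algebra. Wang \cite{wa} recently
constructed such groups, as generalized wreath products and as nonexact
quotients of free groups. Corollary~\ref{lattices} shows that the phenomenon
occurs among arithmetic lattices, including the finitely presented CAT(0)
groups $\Gamma_{p,l}$. A comparison with Example~\ref{product} gives more.

\begin{corollary}
Neither the Akemann--Ostrand property of $\Gamma$ nor the solidity of
$L(\Gamma)$ is invariant under measure equivalence or under quasi-isometry.
The group $\Gamma_{p,l}$ has both properties and $\Gamma_p\times\Gamma_l$ has
neither, although they are cocompact lattices in the same group and have
isomorphic Cayley graphs.
\end{corollary}

It would be natural to hope that the covariant representation of
$(C(X),\Lambda)$ in the Calkin algebra factors through the reduced crossed
product, as it does for bi-exact groups. It need not.

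\begin{example}
Let $\Gamma=\Gamma_{3,5}$, let $e$ be the characteristic function of
$\Gamma_5$, and consider the operator
\[
\Delta=\sum_{a,a'\in S_3}e\,\pi_0(a,a')\,e\,.
\]
Given $a\in S_3$ and $b\in\Gamma_5$, there is exactly one $a'\in S_3$ such
that $aba'^{-1}\in\Gamma_5$. For fixed $a$, the map $b\mapsto aba'^{-1}$
permutes each sphere of $\Gamma_5$. So the characteristic function of each
sphere is an eigenvector of $\Delta$ with eigenvalue $4$, and
$\|\Delta\|_{\rm ess}=4$.

In a regular covariant representation, on the other hand, $\Delta$ is the
adjacency operator of a graph on a subset of $\Lambda$, in which $(g,h)$ has
exactly one neighbour $(ag,a'h)$ for each $a\in S_3$. The components are trees
of degree $4$, since $\Gamma_3$ is free. The reduced norm of $\Delta$ is
therefore $2\sqrt3<4$.
\end{example}

We close with the limits of the method. The density of $\bb Q$ in $k$ was used
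in Lemma~\ref{offA}, so other local fields need a further argument. With three
or more factors, several of the maps $y_i$ can be invertible at once, and one
would have to control the dimension of their joint distribution. We also leave
open the question, recorded in \cite{br}, whether $SL_3(\bb Z)$ has (AO).

\end{document}
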